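\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\HH}{\mathcal H}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[The thin one-phase problem in dimension four]{Regularity of minimizers in dimension four for the thin one-phase problem of small order.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that minimal cones for the thin one-phase problem associated to $(-\Delta)^s$ are trivial in dimension $n\le 4$, provided that $s$ is small. For these $s$, the free boundary of a minimizer has no singular points if $n \le 4$, and in general its singular set has dimension at most $n-5$. We also classify stable cones in $\R^4$.
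\end{abstract}
\maketitle

\section{Introduction}

Let $0<s<1$, and let $g(x,y)\ge0$ be a function on an open set $\mathcal O\subset \R^n\times\R$, even in $y$. We study local minimizers of
\begin{equation}\label{energy}
\int_{\mathcal O}|y|^{1-2s}|\nabla g|^2\,dx\,dy+\HH^n(\{g>0\}\cap\{y=0\})
\end{equation}
and their free boundaries $F(g):=\p_{\R^n}\{g(\cdot,0)>0\}\cap\mathcal O$. This is the \emph{thin one-phase problem}. The trace $u=g(\cdot,0)$ solves a Bernoulli problem for $(-\Delta)^s$.

The problem was introduced by Caffarelli, Roquejoffre and Sire \cite{CRS}. For $s=1/2$, flat free boundaries are $C^{1,\gamma}$ by De Silva and Roquejoffre \cite{DR}, and $C^{2,\gamma}$ by De Silva and Savin \cite{DS1}. The latter estimate was used in \cite{DS2} to show that the singular set of a minimizer has codimension at least $3$. The $C^{1,\gamma}$ estimate and the bound on the singular set were extended to all $s$ in \cite{DSS,EKPSS}.

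These works reduce the regularity of minimizers to the classification of \emph{minimal cones}, that is, global minimizers which are homogeneous of degree $s$. A cone is \emph{trivial} if its trace is a multiple of $(x\cdot e)_+^s$. Minimal cones are trivial for $n\le2$. Fern\'andez-Real and Ros-Oton \cite{FR} proved that axially symmetric stable cones are trivial for $n\le5$, and conjectured that all stable cones are trivial for $n\le6$. Without symmetry, we know of no classification in the literature for $n\ge3$, for any $s$. For the classical one-phase problem, dimensions $3$ and $4$ are due to Caffarelli, Jerison and Kenig \cite{CJK} and to Jerison and Savin \cite{JS}, and dimensions $5$ and $6$ to the recent preprint \cite{OAI}.

Our main result is the following.

\begin{thm}\label{main}
There exists $s_0>0$ such that, if $0<s\le s_0$ and $g$ is a local minimizer of \eqref{energy}, then $F(g)$ is locally a $C^{1,\gamma}$ graph outside a closed singular set. This set is empty if $n\le4$, is discrete if $n=5$, and has Hausdorff dimension at most $n-5$ if $n\ge 6$.
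\end{thm}

It follows from the next theorem, whose second part is the conjecture of \cite{FR} for $n=4$ and small $s$ (see Section 2 for the definition of a stable cone).

\begin{thm}\label{cones}
There exists $s_0>0$ such that for $0<s\le s_0$:
\begin{enumerate}
\item every minimal cone in dimension $n\le4$ is trivial;
\item every stable cone in $\R^4$, with smooth free boundary away from the origin, is trivial.
\end{enumerate}
\end{thm}

The constant $s_0$ comes from a compactness argument and is not explicit. Our proof does not reach the case $s=1/2$ of \cite{DS1}, and we do not settle it here.

The proofs in the classical case use the Hessian of the solution. Here we use only its gradient. As $s\to0$, the traces of the cones converge on $S^3$ to the characteristic function of a set $E$ of half measure. Let $b$ be the length of the barycenter of $E$, normalized to be $1$ for a hemisphere. Testing stability with $|\nabla u|$ and using an explicit calibration, we show that $b>0.47$. On the other hand, if $b>0.47$, then testing with the negative part of a directional derivative shows that the cones are monotone, and hence trivial. No regularity estimate uniform in $s$ is needed. Since regular free boundaries of minimizers are only known to be $C^{1,\gamma}$ when $s\ne1/2$, we obtain the first test from a rearrangement of competitors, rather than from the second variation formula of \cite{FR}.

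The closest earlier results concern the fractional perimeter. Its small order limit was used to study Lawson cones by D\'avila, del Pino and Wei \cite{DDW}, and stable cones of small order are flat in $\R^2$ and $\R^3$ by Caselli \cite{Ca} and Tsiamis \cite{T}. We borrow several ideas from that theory. The radial test functions are those of Cabr\'e, Cinti and Serra \cite{CCS}. The $BV$ estimate follows Cinti, Serra and Valdinoci \cite{CSV}. Our rearrangement extends the comparison with the maximum and the minimum of two competitors used by Savin and Valdinoci \cite{SV}. The use of $|\nabla u|$ as a test function goes back to Sternberg and Zumbrun \cite{SZ}.

The paper is organized as follows. Section 2 contains definitions and known results. We derive the two stability inequalities in Section 3, and construct the limit set in Section 4. Section 5 is devoted to geometric inequalities for subsets of $S^3$. The theorems are proved in Section 6. Two technical lemmas are postponed to Section 7.

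\section{Definitions and basic lemmas}

\subsection{Basic facts.}
From now on $0<s\le1/4$. The constants $C,c_0>0$ are universal, that is independent of $s$ and of the cone, unless otherwise stated. In double integrals in $(x,x')$ we write $f=f(x)$ and $f'=f(x')$. Derivatives in one real variable are denoted by dots.

Minimizers are locally $C^s$ and nondegenerate, and their traces are $s$-harmonic where positive \cite{CRS,EKPSS}. We use the following result of \cite{EKPSS}.

\begin{thm}\label{known}
Let $k_s^*$ be the first dimension in which a nontrivial minimal cone exists. Then $k_s^*\ge3$. If $g$ is a local minimizer, then outside a closed singular set $F(g)$ is locally a $C^{1,\gamma}$ graph, with the positive phase on one side. The singular set is empty if $n<k_s^*$, discrete if $n=k_s^*$, and of dimension at most $n-k_s^*$ if $n>k_s^*$.
\end{thm}

In particular, a minimal cone in dimension $k_s^*$ is singular only at the origin. By Fubini's theorem, a minimal cone remains minimal when we add a variable on which it does not depend.

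Let $K:=|x-x'|^{-4-2s}$. If $u$ is homogeneous of degree $s$ in $\R^4$, and $v-u\in H^s$ has compact support, we set
$$J(v)-J(u):=\frac12\iint K\big[(v-v')^2-(u-u')^2\big]+\Lambda\int\big(\chi_{\{v>0\}}-\chi_{\{u>0\}}\big).$$
If $u$ is the trace of a minimal cone, then $J(v)-J(u)\ge0$ for all such $v\ge0$, with a suitable $\Lambda=\Lambda(s)>0$. Indeed, the cone is the Caffarelli--Silvestre extension of $u$, and the extension of $v-u$ can be cut off at radius $R$ at a cost $O(R^{-s})$ (see also \cite[Section 2]{FR}). For $Y\in C_c^\infty(\R^4;\R^4)$ we write
$$j_Y(t):=J\big(u(x+tY(x))\big)-J(u).$$
We denote $\Omega:=\{u>0\}$ and $d(x):=\operatorname{dist}(x,\Omega^c)$.

\begin{defn}
A nonzero continuous $u\ge0$ in $\R^4$, homogeneous of degree $s$, is a \emph{stable cone} if $\Omega$ is a smooth domain away from $0$, $(-\Delta)^su=0$ in $\Omega$, $u/d^s$ is a positive constant on $\p\Omega\setminus\{0\}$, and
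\begin{equation}\label{stab}
\dot j_Y(0)=0,\qquad \ddot j_Y(0)\ge0\qquad\text{for all } Y\in C_c^\infty(\R^4\setminus\{0\};\R^4).
\end{equation}
\end{defn}

\subsection{Admissible cones.}
We call $u:\R^4\to[0,\infty)$ an \emph{admissible cone} if it is either a stable cone, or the trace of a nonzero minimal cone in dimension $3$ or $4$ which is singular at most at the origin. In dimension $3$ we add a variable. We write
$$V:=\nabla u,\qquad w:=|V|,\qquad N:=V/w\ \text{ in }\Omega,\qquad V_a:=V\cdot a,$$
and $V_a=V_a^+-V_a^-$. Since $x\cdot V=su$, we have $w>0$ in $\Omega$.

\begin{lem}\label{weight}
If $u$ is admissible, then $u\in W^{1,1}_{loc}$ and, with constants depending on $u$ and $s$,
\begin{equation}\label{W}
\int_{B_r(x)}w\asymp r^4(r+d(x))^{s-1},\qquad x\in\overline\Omega,\quad r>0.
\end{equation}
\end{lem}

\begin{proof}
It suffices to argue before adding a variable. Away from $0$, the quotient $u/d^s$ is continuous up to $\p\Omega$ by \cite{RS}, and it is positive there (by nondegeneracy, for minimizers). Hence the rescalings of $u$ at free boundary points on the unit sphere converge, uniformly with respect to the point, to positive multiples of $(x\cdot e)^s_+$. By interior estimates their gradients converge in the open half-space. Thus $w\asymp d^{s-1}$ near the free boundary on the unit sphere, and then in all of $\Omega$ by homogeneity. Since $\Omega$ is a cone over a $C^1$ domain, \eqref{W} follows by integration.
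\end{proof}

\subsection{The kernels.}
For $x,x'\in S^3$ let $c:=x\cdot x'$ and $k_s(\tau,c):=(2\cosh\tau-2c)^{-2-s}$. For $0\le s\le 1/4$ we define
$$P_s:=\int_\R k_s\,d\tau,\qquad D_s:=\int_\R(\cosh\tau-1)k_s\,d\tau,\qquad Q_s:=P_s+D_s.$$
Since $2\cosh\tau-2c=4\sinh^2(\tau/2)+|x-x'|^2$, we have
\begin{equation}\label{ker}
P_s\asymp|x-x'|^{-3-2s},\qquad 0<D_s\le C|x-x'|^{-1-2s}.
\end{equation}
As $s\to0$ these kernels converge, locally uniformly off the diagonal, to $P:=P_0$, $D:=D_0$ and $Q:=Q_0$. The limits are increasing and convex in $c$. They can be expressed through
$$q(c):=\int_0^\infty\frac{d\tau}{\cosh\tau-c}=\frac{\pi-\vartheta}{\sin\vartheta},\qquad c=\cos\vartheta,$$
which satisfies $(1-c^2)\dot q=1+cq$. Namely,
\begin{equation}\label{PDQ}
\begin{gathered}
P=\frac{\dot q}2,\qquad D=-\frac12\frac{d}{dc}\big((1-c)q\big)=\frac{q-1}{2(1+c)},\\
Q=\frac12\frac d{dc}(cq)=\frac{q+c}{2(1-c^2)},\qquad P-cQ=\frac12.
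\end{gathered}
\end{equation}

\section{Stability inequalities}

In this section we prove the following proposition, in which all integrals are over $S^3$.

\begin{prop}\label{sphere}
Let $u$ be admissible. Then
\begin{equation}\label{S1}
\iint P_s\,(ww'-V\cdot V')\le\iint D_s\,V\cdot V',
\end{equation}
and for every unit vector $a$,
\begin{equation}\label{S2}
\int V_a^-\,G_a\le0,\qquad G_a(x):=\int\big(P_s\,V_a^+(x')+D_s\,V_a(x')\big)\,dx'.
\end{equation}
\end{prop}

By \eqref{W} and \eqref{ker}, the function $\int D_sw'\,dx'$ is bounded. So the right-hand side of \eqref{S1} is finite and $G_a$ is bounded below. We first work in $\R^4$, with the smooth kernels $K_\eps:=(|x-x'|^2+\eps^2)^{-2-s}$.

\begin{lem}\label{second}
The function $j_Y$ is smooth near $0$. If $\hat Y:=\dv(Y\otimes Y)$, then
$$\ddot j_Y(0)+\dot j_{\hat Y}(0)=2\lim_{\eps\to0}\iint K_\eps\,(Y\cdot V)\,(Y-Y')\cdot V'.$$
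\end{lem}

\begin{proof}
Let $u_t:=u(x+tY)$, and define $j_Y^\eps$ with $K_\eps$ in place of $K$. Fix an open ball $B$ containing the support of $Y$. After a change of variables, the contribution of $B\times B$ to $j^\eps_Y$ is the integral of $(u-u')^2$ against a kernel whose $t$-derivatives are bounded by a multiple of $K$, uniformly in $\eps$. The remaining terms are integrals of $u_t$, $u_t^2$ and $\chi_{\{u_t>0\}}$ against smooth functions. Hence $j_Y^\eps\to j_Y$ with all derivatives near $t=0$.

Now fix $\eps$. With $\Psi(z):=\|K_\eps\|_{L^1}z^2+\Lambda\chi_{\{z>0\}}$ we have
$$j_Y^\eps(t)=\int\big(\Psi(u_t)-\Psi(u)\big)-\iint K_\eps(u_tu_t'-uu').$$
For $f\in L^1_{loc}$, the first two derivatives of $f(x+tY)$ at $t=0$, in the sense of distributions, are $Y\cdot\nabla f$ and $\dv(Y\,(Y\cdot\nabla f))-\hat Y\cdot\nabla f$. Thus the first integral does not contribute to $\ddot j^\eps_Y(0)+\dot j^\eps_{\hat Y}(0)$. The second one contributes
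$$-2\iint K_\eps(Y\cdot V)(Y'\cdot V')+2\int(Y\cdot V)\,Y\cdot(K_\eps*V),$$
as claimed.
\end{proof}

\begin{lem}\label{eucl}
Let $u$ be admissible and $\eta,\varphi\in C_c^\infty(\R^4\setminus\{0\})$, with $\eta\ge0$. Then
\begin{gather}
\iint K\eta\eta'(ww'-V\cdot V')\le\frac12\iint K(\eta-\eta')^2\,V\cdot V',\label{E1}\\
\iint K(\varphi-\varphi')^2\,V_aV_a'\ge0.\label{E2}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{W}, $K(\varphi-\varphi')^2ww'$ is integrable. Minimizers satisfy \eqref{stab} as well. So in both cases Lemma \ref{second} gives, after symmetrizing,
\begin{equation}\label{scalar}
0\le\ddot j_{\varphi a}(0)=\iint K(\varphi-\varphi')^2V_aV_a',
\end{equation}
which is \eqref{E2}.

If $u$ is a stable cone, then $u/d^s$ is smooth up to $\p\Omega\setminus\{0\}$ by \cite{G}. Hence $N$ extends smoothly, and we may take $Y=\eta N$. The integral in Lemma \ref{second} is then
$$\frac12\iint K_\eps(\eta-\eta')^2V\cdot V'-\iint K_\eps\eta\eta'(ww'-V\cdot V'),$$
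and \eqref{E1} follows as $\eps\to0$.

Now let $u$ be the trace of a minimal cone. Let $de$ be the uniform probability measure on $S^3$, and for small $t>0$ set $u_e(x):=u(x+t\eta(x)e)$. For each $x$, let $p\mapsto v_p(x)$, $0<p<1$, be the nondecreasing rearrangement of $e\mapsto u_e(x)$. By the Hardy--Littlewood inequality,
$$\Pi_t(x,x'):=\int_0^1v_pv_p'\,dp-\int u_eu_e'\,de\ge0.$$
By equimeasurability,
$$\int_0^1(v_p-v_p')^2dp=\int(u_e-u_e')^2de-2\Pi_t,\qquad \int_0^1\chi_{\{v_p>0\}}dp=\int\chi_{\{u_e>0\}}de.$$
Moreover $v_p\ge0$, and $v_p=u$ outside the support of $\eta$. Thus $v_p$ is a competitor for almost every $p$, and
$$0\le\int_0^1\big(J(v_p)-J(u)\big)dp=\int j_{\eta e}(t)\,de-\iint K\,\Pi_t.$$
Since $\int e\otimes e\,de=I/4$, formula \eqref{scalar} gives
$$\lim_{t\to0}t^{-2}\int j_{\eta e}(t)\,de=\frac18\iint K(\eta-\eta')^2V\cdot V'.$$
The value of $\Pi_t$ does not change if we replace $u_e$ and $v_p$ by $u_e-u$ and $v_p-u$. At a point of differentiability, $(u_e-u)/t\to\eta V\cdot e$ uniformly in $e$. The rearrangement of $e\mapsto V\cdot e$ is $w\varrho(p)$, for a fixed function $\varrho$ with $\int\varrho^2=1/4$. Therefore
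$$t^{-2}\Pi_t\to\tfrac14\eta\eta'(ww'-V\cdot V')\quad\text{a.e.},$$
and Fatou's lemma gives \eqref{E1}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sphere}]
Write $x=e^\rho\omega$ and $x'=e^{\rho+\tau}\omega'$. If $f_1,f_2$ are homogeneous of degree $s-1$, then
$$Kf_1(x)f_2(x')\,dx\,dx'=e^{2\rho+\tau}k_s\,f_1(\omega)f_2(\omega')\,d\rho\,d\tau\,d\omega\,d\omega'.$$
Take $\eta=L^{-1/2}e^{-\rho}\zeta(\rho/L)$, where $0\le\zeta\in C_c^\infty(\R)$ and $\int\zeta^2=1$. Take also $\varphi=\eta\,h(\omega)$ with $h\in C^\infty(S^3)$. Then
$$\int e^{2\rho+\tau}\eta\eta'\,d\rho=z_L(\tau),\qquad \int e^{2\rho+\tau}(\varphi-\varphi')^2d\rho=e^\tau h^2+e^{-\tau}h'^2-2z_Lhh',$$
where $z_L\ge0$ and $0\le1-z_L\le C\tau^2/L^2$. Recall that $k_s$ is even in $\tau$, and note that $\int\tau^2k_s\,d\tau\le2D_s$. As $L\to\infty$, \eqref{E1} yields \eqref{S1}, and \eqref{E2} yields
\begin{equation}\label{h}
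\iint P_s(h-h')^2V_aV_a'+2\iint D_s\,h^2\,V_aV_a'\ge0.
\end{equation}

By \eqref{S1} we have $\iint P_s|N-N'|^2ww'<\infty$. Hence, by Lemma \ref{approx}, we may use in \eqref{h} the function $h=\min\{1,(N\cdot a)^-/\eps\}$. We let $\eps\to0$, so that $h$ increases to $\chi_{\{V_a<0\}}$. On the pairs with $V_aV_a'<0$, the first integral converges monotonically to $-2\iint P_sV_a^-(V_a^+)'$. On the pairs with $V_a,V_a'>0$ it vanishes.

It remains to consider the pairs with $V_a,V_a'<0$. If $0<\xi\le\xi'$ are the two values of $(N\cdot a)^-$, then $|h-h'|\le1-\xi/\xi'$. Hence
$$(h-h')^2V_aV_a'\le(\xi'-\xi)^2ww'\le|N-N'|^2ww',$$
and this part tends to $0$ by dominated convergence. The second integral in \eqref{h} tends to $-2\iint D_sV_a^-V_a'$, and we obtain \eqref{S2}.
\end{proof}

\section{The limit set}

In this section and in Section 6 we multiply $u$ by a constant so that $\max_{S^3}u=1$. This does not affect the inequalities of Section 3.

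\begin{lem}\label{BV}
If $u$ is admissible, then for all $x_0\in S^3$ and $r>0$,
\begin{equation}\label{dens}
\int_{S^3\cap B_r(x_0)}w\le Cr^2,\qquad C\text{ universal}.
\end{equation}
\end{lem}

\begin{proof}
Let $\Theta$ be the supremum of $r^{-3}\int_{B_r(x_0)}w$ over $x_0\in S^3$ and $r\le1/2$, where the integral is now taken in $\R^4$. It is finite by \eqref{W}. By homogeneity it suffices to show that $\Theta\le C$.

Let $r\le1/8$ and $B_r=B_r(x_0)$. We apply \eqref{E1} with a standard cutoff $\eta$, equal to $1$ in $B_r$ and supported in $B_{2r}$. The left-hand side is at least
$$c_0r^{-4-2s}\Big[\Big(\int_{B_r}w\Big)^2-\Big|\int_{B_r}V\Big|^2\Big],$$
and $|\int_{B_r}V|\le Cr^3$ by the divergence theorem.

For the right-hand side, set $H:=K_\eps(\eta-\eta')^2$. Integrating by parts,
$$\iint H\,V\cdot V'=-\frac12\iint(\nabla_x\cdot\nabla_{x'}H)\,(u-u')^2.$$
The last kernel vanishes unless one of the points is in $B_{2r}$. With $z=x'-x$, it is bounded by $Cr^{-2}|z|^{-4-2s}\min\{1,r/|z|\}$, uniformly in $\eps$. For $|z|\le2r$ we use
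$$\int_{B_{2r}}(u(x)-u(x+z))^2dx\le C|z|\int_{B_{4r}}w\le C|z|r^3\Theta.$$
For $|z|>2r$ we use $(u-u')^2\le C(1+|z|)^{1/2}$. Thus the right-hand side of \eqref{E1} is at most $Cr^{2-2s}(1+\Theta)$, and
$$\Big(r^{-3}\int_{B_r}w\Big)^2\le C(1+\Theta),\qquad r\le1/8.$$
By homogeneity and a covering argument, the same bound holds for $r\le1/2$. Hence $\Theta^2\le C(1+\Theta)$.
\end{proof}

For a set $E\subset S^3$ of finite perimeter we denote by $\Sigma$ its reduced boundary and by $\nu$ its inner unit normal, regarded as a vector in $\R^4$. We set
$$d\sigma:=\frac1{4\pi}\,d\HH^2|_\Sigma,\qquad m:=\int d\sigma,\qquad \mathbf b:=\int\nu\,d\sigma=\frac3{4\pi}\int_Ex\,d\HH^3,\qquad b:=|\mathbf b|.$$
For a hemisphere, $m=b=1$. We shall have
\begin{equation}\label{densE}
\HH^3(E)=\tfrac12\HH^3(S^3),\qquad \sigma(B_r(x))\le Cr^2\quad\text{for all }x,r.
\end{equation}

\begin{prop}\label{limit}
Let $u_j$ be admissible cones with exponents $s_j\to0$. Along a subsequence, $u_j\to\chi_E$ in $L^1(S^3)$, where $E$ satisfies \eqref{densE}. Moreover $\frac1{4\pi}V_j\,d\HH^3\rightharpoonup\nu\,d\sigma$, and
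\begin{equation}\label{S0}
\iint P\,(1-\nu\cdot\nu')\,d\sigma\,d\sigma'\le\iint D\,\nu\cdot\nu'\,d\sigma\,d\sigma'.
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{BV} we may assume that $u_j\to u_*$ in $L^1(S^3)$, with $0\le u_*\le1$. We drop the index $j$. At $x\in\Omega\cap S^3$, the equation $(-\Delta)^su=0$ reads
$$\int_{S^3}\Big(\int_\R e^{2\tau}k_s\,d\tau\Big)(u-u')\,d\HH^3+u\int_{S^3}\int_\R\big(e^{(2-s)\tau}-e^{2\tau}\big)k_s\,d\tau\,d\HH^3=0.$$
For $|\tau|\ge1$ we have $k_s=e^{-(2+s)|\tau|}(1+O(e^{-|\tau|}))$. Hence the first kernel equals $1/s+R_s$, with $-C\le R_s\le C|x-x'|^{-3-2s}$. The coefficient of $u$ in the second term is $-\pi^2/s+O(1)$. Let $\langle u\rangle$ denote the mean of $u$ on $S^3$. Since $\HH^3(S^3)=2\pi^2$, we get
\begin{equation}\label{eqsmall}
\frac12u-\langle u\rangle+\frac s{2\pi^2}\int R_s(u-u')\,d\HH^3=O(s)\qquad\text{in }\Omega\cap S^3.
\end{equation}
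At a maximum point of $u$ this gives $\langle u\rangle\ge\frac12-Cs$. By Lemma \ref{BV},
$$\iint|x-x'|^{-3-2s}|u-u'|\le C\int_{S^3}w\le C.$$
So \eqref{eqsmall} also gives $\|u-2\langle u\rangle\chi_\Omega\|_{L^1}\le Cs$. It follows that $u_*=2\langle u_*\rangle\chi_E$ for some set $E$, with $2\langle u_*\rangle\ge1$. Taking the mean, we see that $E$ has half measure. Since $u_*\le1$, we conclude that $u_*=\chi_E$.

On $S^3$ we have $V=\nabla_{S^3}u+su\,x$, which gives the convergence of $V_j$. We may assume that $\frac1{4\pi}w_j\,d\HH^3\rightharpoonup\mu$. Then $\mu\ge\sigma$, and \eqref{densE} follows from \eqref{dens}. By \eqref{ker} and \eqref{dens},
\begin{equation}\label{ui}
\int_{S^3\cap B_r(x)}D_s\,w'\le Cr^{1/2},\qquad x\in S^3,\quad r\le1.
\end{equation}
So the right-hand side of \eqref{S1} passes to the limit. On the left-hand side the integrand is nonnegative. We replace $P_s$ by $\min\{P_s,M\}$, pass to the limit, use $\mu\ge\sigma$, and let $M\to\infty$. This proves \eqref{S0}.
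\end{proof}

\section{Sets of half measure in $S^3$}

Throughout this section $E$ satisfies \eqref{densE}. We prove two facts about $b$. The first one uses stability.

\begin{prop}\label{balanced}
If $E$ satisfies \eqref{S0}, then $b>0.47$.
\end{prop}

The second one involves the kernel
$$\kappa:=\min\{Q,\max\{D,\tfrac23\}\},\qquad D\le\kappa\le Q.$$

\begin{prop}\label{unbalanced}
For every $x\in S^3$ and every unit vector $a$,
$$\int\kappa(x\cdot x')\,a\cdot\nu'\,d\sigma'\ge\frac23\,a\cdot\mathbf b-0.304.$$
\end{prop}

Given $x\in S^3$, we use the polar coordinates $x'=\cos\vartheta\,x+\sin\vartheta\,\omega$, with $\omega$ in the unit sphere $S^2$ of $x^\perp$. We set $c=\cos\vartheta$ and $e_\vartheta=\p_\vartheta x'$. For $a\in\R^4$, we denote by $a^T$ its projection on the tangent space at $x'$. The main step towards Proposition \ref{balanced} is the following calibration.

\begin{lem}\label{calib}
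For every $x\in\Sigma$, with $\nu=\nu(x)$,
$$\int\big[P(1-\nu\cdot\nu')-D\,\nu\cdot\nu'\big]\,d\sigma'\ge\frac16-\frac9{10}\,\nu\cdot\mathbf b.$$
\end{lem}

\begin{proof}
Let $\lambda:=9/10$ and $\nu^\perp:=\nu-(\nu\cdot\omega)\omega$, so that $\nu^T=\nu^\perp+c(\nu\cdot\omega)e_\vartheta$. For any function $\psi(c)$, the field
$$Z:=-\frac{\dot\psi}2\,\nu^\perp+\frac{\psi}{1-c^2}(\nu\cdot\omega)\,e_\vartheta$$
is divergence free in $S^3\setminus\{\pm x\}$, because $\dv_{S^2}\nu^\perp=-2\nu\cdot\omega$. We look for $\psi$ such that
\begin{equation}\label{Y}
|(Q-\lambda)\nu^T+Z|\le P.
\end{equation}
It suffices to have
$$\Big|Q-\lambda-\frac{\dot\psi}2\Big|\le P,\qquad \Big|c(Q-\lambda)+\frac\psi{1-c^2}\Big|\le P.$$
By \eqref{PDQ}, the second condition is equivalent to
\begin{equation}\label{box}
\lambda c(1-c^2)-\frac{1+c^2}2-cq\ \le\ \psi\ \le\ (1-c^2)\Big(\frac12+\lambda c\Big).
\end{equation}
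Consider
$$\psi_1:=(1-c)(2\lambda-q)-\frac23,\qquad \psi_2:=(1+c)(q-2\lambda).$$
Again by \eqref{PDQ}, the quantity $Q-\lambda-\dot\psi_i/2$ equals $P$ for $i=1$ and $-P$ for $i=2$. The difference $\psi_1-\psi_2=4\lambda-\frac23-2q$ is decreasing. It is positive near $c=-1$ and negative near $c=1$.

By Lemma \ref{elem}, $\min\{\psi_1,\psi_2\}$ satisfies \eqref{box}, and the lower bound is strict for $|c|<1$. We round its only corner from below, keeping the derivative between $\dot\psi_1$ and $\dot\psi_2$. This gives a smooth $\psi$ which satisfies \eqref{Y}. Near $c=-1$ we have $\psi=\psi_2$, so $Z$ is bounded near $-x$. As $c\to1$ we have $\psi=\psi_1\to-2/3$.

Let $B$ be the geodesic ball of radius $\eps$ centered at $x$. For almost every $\eps$, the divergence theorem in $E\setminus B$ gives
$$\int_{\Sigma\setminus B}Z\cdot\nu'\,d\sigma'=-\frac{\psi(\cos\eps)}{4\pi}\int_{S^2}(\nu\cdot\omega)\,\chi_E(\cos\eps\,x+\sin\eps\,\omega)\,d\omega.$$
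Since $x$ is in the reduced boundary, the last integral tends to $\int_{S^2}(\nu\cdot\omega)_+=\pi$ along a sequence of such $\eps\to0$. So the left-hand side tends to $1/6$. On the other hand, \eqref{Y} gives
$$P(1-\nu\cdot\nu')-D\,\nu\cdot\nu'=P-Q\,\nu\cdot\nu'\ge Z\cdot\nu'-\lambda\,\nu\cdot\nu'.$$
We integrate over $\Sigma\setminus B$ and let $\eps\to0$. The term with $P$ converges monotonically, and $D$ is integrable by \eqref{densE}.
\end{proof}

\begin{lem}\label{perim}
We have $m\ge\frac43-0.54\,b^2$.
\end{lem}

\begin{proof}
Choose $x,x'\in S^3$ at random, uniformly among the pairs at geodesic distance $\pi/4$. Let $p$ be the probability that $\chi_E(x)\ne\chi_E(x')$. The geodesic flow preserves the measure, and the mean of $|\nu\cdot\omega|$ on $S^2$ is $1/2$. Hence
$$p\le\frac\pi4\cdot\frac12\cdot\frac{4\pi m}{2\pi^2}=\frac m4.$$
Let $\chi_k$ be the component of $\chi_E$ in the spherical harmonics of degree $k$, with norms taken for the uniform probability measure. By the Funk--Hecke formula,
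$$p=2\sum_{k\ge1}(1-\gamma_k)\|\chi_k\|^2,\qquad \gamma_k=\frac{\sqrt2\,\sin((k+1)\pi/4)}{k+1}.$$
Here $\gamma_1=1/\sqrt2$, and $\gamma_k\le1/3$ for $k\ge2$. Also $\sum_{k\ge1}\|\chi_k\|^2=1/4$ and $\|\chi_1\|^2=16b^2/(9\pi^2)$. Thus
$$m\ge\frac43-8\Big(\frac1{\sqrt2}-\frac13\Big)\frac{16}{9\pi^2}\,b^2\ge\frac43-0.54\,b^2. \qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{balanced}]
We integrate Lemma \ref{calib} with respect to $\sigma$ and use \eqref{S0}. This gives $m\le5.4\,b^2$. By Lemma \ref{perim}, $5.94\,b^2\ge4/3$. Hence $b^2>0.224>0.47^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{unbalanced}]
Let $f:=\kappa-\frac23=(D-\frac23)_+-(\frac23-Q)_+$, a nondecreasing function of $c$. From \eqref{PDQ},
\begin{equation}\label{values}
\begin{gathered}
Q(0)=\frac\pi4,\qquad D(\tfrac12)=Q(-\tfrac12)=\frac{4\pi}{9\sqrt3}-\frac13\in(0.4727,\,0.4729),\\
D(\tfrac1{\sqrt2})\in(0.683,\,0.684).
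\end{gathered}
\end{equation}
So $f_+$ is supported in $\{c>1/2\}$, and $f_-$ in $\{c<0\}$. By \eqref{ker}, $f=O(1/\vartheta)$ near $x$, so the divergence theorem applies to $fa^T$. Since $\int_{S^3}\dv(fa^T)=0$, we may replace $\chi_E$ by $\chi_E-\frac12$ in it and obtain
$$\Big|\int f\,a\cdot\nu'\,d\sigma'\Big|\le\frac1{8\pi}\int_{S^3}|\dv(fa^T)|\,d\HH^3.$$
Write $a=\alpha x+\beta e$, with $e\in S^2$ and $\alpha^2+\beta^2=1$. Then
$$\dv(fa^T)=\alpha\big[(1-c^2)\dot f-3cf\big]-\beta\sqrt{1-c^2}\,(e\cdot\omega)\big[c\dot f+3f\big].$$
As $d\HH^3=\sqrt{1-c^2}\,dc\,d\omega$, the bound above is at most $|\alpha|R+|\beta|T\le\sqrt{R^2+T^2}$, where
$$R:=\frac12\int_{-1}^1\Big|\frac d{dc}\big((1-c^2)^{3/2}f\big)\Big|\,dc,\qquad T:=\frac14\int_{-1}^1(1-c^2)|c\dot f+3f|\,dc.$$

\textit{Estimate of $T$.} The function $c\dot f+3f$ has the sign of $f$. Integrating by parts on the supports of $f_\pm$, we find $T=\frac12\int|f|\,dc$. Let $c_1=1/\sqrt2$, so that $q(c_1)=3\sqrt2\pi/4$. By \eqref{PDQ}, \eqref{values} and the monotonicity of $D$,
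$$\int f_+\le\frac{1-c_1}2\Big(q(c_1)-\frac43\Big)+\Big(D(c_1)-\frac23\Big)\Big(c_1-\frac12\Big)<0.297.$$
Next, $\int_{-1}^0Q\,dc=1/2$, and on $[-\frac12,0]$ the convex function $Q$ lies below its chord. Hence
$$\int f_-=\frac16+\int_{-1}^0\Big(Q-\frac23\Big)_+\le\frac16+\frac{(Q(0)-\frac23)^2}{4\,(Q(0)-Q(-\frac12))}<0.179.$$
Thus $T<0.238$.

\textit{Estimate of $R$.} The derivative of $(1-c^2)^{3/2}(Q-\frac23)$ is $\sqrt{1-c^2}\,(1+2c)$. So $(1-c^2)^{3/2}f_-$ increases and then decreases, and its maximum is
$$\frac{3\sqrt3}8\Big(\frac23-Q(-\tfrac12)\Big)<0.1261.$$
On the other side,
$$(1-c^2)^{3/2}\Big(D-\frac23\Big)=\frac12(1-\cos\vartheta)(\pi-\vartheta-\sin\vartheta)-\frac23\sin^3\vartheta.$$
Its derivative in $\vartheta$ is $\frac12\ell(\vartheta)\sin\vartheta$, where $\ell:=\pi-\vartheta-2\sin\vartheta-2\sin2\vartheta$ is decreasing on $(0,\pi/3)$. So $(1-c^2)^{3/2}f_+$ also increases and then decreases. We have $\ell(\pi/8)>0>\ell(\pi/6)>-0.115$, and the value of the function at $\vartheta=\pi/6$ is less than $0.0586$. Its maximum is therefore less than
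$$0.0586+\frac{0.115}4\cdot\frac\pi{24}<0.0624.$$
Now $R$ is the sum of the two maxima, so $R<0.189$. Finally $0.189^2+0.238^2<0.304^2$.
\end{proof}

\section{Proof of the main theorem}

We first observe that monotonicity in one direction is enough.

\begin{lem}\label{mono}
If $u$ is admissible and $V_a\ge0$, $V_a\not\equiv0$ for some unit vector $a$, then $u$ is trivial.
\end{lem}

\begin{proof}
Let $\mathbf v:=\int_{S^3}V$, so that $a\cdot\mathbf v>0$. Let $\mathcal A$ be the set of unit vectors $e$ with $e\cdot\mathbf v>0$ and $V_e\ge0$. It is nonempty, and relatively closed in the hemisphere $\{e\cdot\mathbf v>0\}$. If $e\in\mathcal A$ and $\tilde e$ is a unit vector, then \eqref{ker} and \eqref{dens} give
$$G_{\tilde e}\ge c_0\int V_{\tilde e}+\int D_sV_{\tilde e}'\ge c_0\,e\cdot\mathbf v-C|e-\tilde e|.$$
For $\tilde e$ close to $e$ this is positive, and \eqref{S2} implies $V_{\tilde e}^-=0$. Hence $\mathcal A$ is open, and it is the whole hemisphere. It follows that $V$ is almost everywhere a nonnegative multiple of $\mathbf v$. So $u$ is a nondecreasing function of $x\cdot\mathbf v$. Being nonnegative and homogeneous of degree $s$, it is a multiple of $(x\cdot\mathbf v)_+^s$.
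\end{proof}

\begin{proof}[Proof of Theorem \ref{cones}]
Suppose that the theorem fails along a sequence $s_j\to0$. If (1) fails for $s_j$, then $k^*_{s_j}\in\{3,4\}$ by Theorem \ref{known}, and a nontrivial minimal cone in that dimension is singular only at the origin. So in either case there are nontrivial admissible cones $u_j$ with exponents $s_j$.

Let $E$ be given by Proposition \ref{limit}. By Proposition \ref{balanced}, $b>0.47$. Set $a:=\mathbf b/b$. By Proposition \ref{unbalanced},
\begin{equation}\label{pos}
\int\kappa(x\cdot x')\,a\cdot\nu'\,d\sigma'\ge\frac23\cdot0.47-0.304>0.009\qquad\text{for all }x\in S^3.
\end{equation}
Let $\kappa_s:=\min\{Q_s,\max\{D_s,\frac23\}\}$. Since $0\le\kappa_s-D_s\le P_s$, the function $G_a$ associated with $u_j$ satisfies
$$G_a(x)\ge\int_{S^3}\kappa_{s_j}(x\cdot x')\,a\cdot V_j(x')\,d\HH^3(x').$$
We have $\kappa_s\le D_s+\frac23$, and $\kappa_s\to\kappa$ locally uniformly off the diagonal. By \eqref{dens}, \eqref{ui} and the weak convergence of $V_j$, the last integral converges to $4\pi$ times the integral in \eqref{pos}, uniformly in $x$. Hence $G_a>0$ on $S^3$ for large $j$, and \eqref{S2} gives $a\cdot V_j\ge0$. Moreover $\int_{S^3}a\cdot V_j\to4\pi b>0$. By Lemma \ref{mono} the cone $u_j$ is trivial, a contradiction.
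\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{cones}, $k_s^*\ge5$ for $s\le s_0$. Now apply Theorem \ref{known}.
\end{proof}

\section{Two technical lemmas}

The first lemma was used in the proof of Proposition \ref{sphere}. It is a version of the usual regularization for jump Dirichlet forms on doubling spaces.

\begin{lem}\label{approx}
Let $u$ be admissible. Let $h$ be bounded and continuous in $\Omega\cap S^3$, with
$$\mathcal E(h):=\iint P_s(h-h')^2ww'<\infty.$$
Then there are uniformly bounded $h_k\in C^\infty(S^3)$ such that $h_k\to h$ pointwise in $\Omega\cap S^3$ and $\mathcal E(h_k-h)\to0$.
\end{lem}

\begin{proof}
In this proof constants depend on $u$ and $s$. Let $d\mu=w\,d\HH^3$ on $S^3$. By \eqref{W} and homogeneity, $\mu(B_r(x))\asymp r^3(r+d(x))^{s-1}$ for $x\in\overline\Omega\cap S^3$ and $r\le 1$. So $\mu$ is doubling, and $\mu(B_r(x))\le C(r/\eps)^{2+s}\mu(B_\eps(x))$ for $r\le\eps$.

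Fix a smooth cutoff $\phi\ge0$, equal to $1$ in $B_{1/2}$ and supported in $B_1$, and define
$$h_\eps(x):=\int\phi_\eps(x,z)h(z)\,d\mu(z),\qquad \phi_\eps(x,z):=\frac{\phi((x-z)/\eps)}{\int\phi((x-z')/\eps)\,d\mu(z')}.$$
This function is smooth near $\overline\Omega\cap S^3$, and we extend it by a cutoff. It is bounded by $\sup|h|$ and converges to $h$ in $\Omega\cap S^3$. By doubling, $\int\phi_\eps(x,z)\,d\mu(x)\le C$.

If $|x-x'|\ge4\eps$, $z\in B_\eps(x)$ and $z'\in B_\eps(x')$, then $P_s(x\cdot x')\le CP_s(z\cdot z')$. By Jensen's inequality, such pairs $(x,x')$ contribute at most $C\mathcal E(h)$ to $\mathcal E(h_\eps)$. If $|x-x'|<4\eps$, then
$$(h_\eps-h_\eps')^2\le\frac{C|x-x'|^2}{\eps^2\,\mu(B_\eps(x))^2}\iint_{B_{5\eps}(x)\times B_{5\eps}(x)}(h(z)-h(z'))^2\,d\mu\,d\mu.$$
Also
$$\int_{B_{4\eps}(x)}P_s\,|x-x'|^2\,d\mu(x')\le C\eps^{-1-2s}\mu(B_\eps(x)).$$
So these pairs contribute at most
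$$C\eps^{-3-2s}\iint_{|z-z'|<10\eps}(h(z)-h(z'))^2\,d\mu\,d\mu\le C\mathcal E(h).$$
Thus $h_\eps-h_\eps'$ is bounded in $L^2(P_s\,d\mu\,d\mu)$, and it converges weakly to $h-h'$. By Mazur's lemma, suitable convex combinations of the $h_\eps$ have the required properties.
\end{proof}

The second lemma contains the inequalities used in Lemma \ref{calib}. Recall that $\lambda=0.9$.

\begin{lem}\label{elem}
For $|c|<1$, both $\psi_1$ and $\psi_2$ are strictly larger than the left-hand side of \eqref{box}. The right-hand side of \eqref{box} is at least $\psi_1$ for $c\ge0$, and at least $\psi_2$ for $c\le0$.
\end{lem}

\begin{proof}
All derivatives of $q$ are positive, and
$$q(-1)=1,\quad q(-\tfrac12)=\frac{2\pi}{3\sqrt3},\quad q(0)=\frac\pi2,\quad \dot q(0)=1,\quad q(\tfrac12)=\frac{4\pi}{3\sqrt3}.$$
Hence $q$ is convex and $(q-\frac\pi2-c)/c^2$ is increasing. With $y:=1+c$, this gives
\begin{align*}
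q&\le1+0.42\,y\ \text{ on }[-1,-\tfrac12], & q&\le1+0.58\,y\ \text{ on }[-1,0],\\
q&\le1.571+c+1.4\,c^2\ \text{ on }[0,\tfrac12], & q&\ge1.57+c+0.55\,c^2\ \text{ on }[-\tfrac12,1).
\end{align*}
The first statement says that $H_1>2/3$ and $H_2>0$, where
\begin{align*}
H_1&:=(2c-1)q+\tfrac12(1+c^2)+0.9\,(1-c)^2(2+c),\\
H_2&:=(2c+1)q+\tfrac12(1+c^2)-0.9\,(1+c)^2(2-c).
\end{align*}

On $[-1,0]$ we get $H_1\ge0.72-0.12\,c+1.66\,c^2+0.9\,c^3\ge0.72$. On $[0,\frac12]$, using $c(c-0.15)^2\ge0$,
$$H_1\ge0.729-0.558\,c+1.1\,c^2+3.7\,c^3\ge0.729-0.642\,c+2.21\,c^2>0.68.$$
On $[\frac12,1)$ we have $H_1\ge(2c-1)+\frac58+1.8\,(1-c)^2>1$.

On $(-1,-\frac12]$ we get $H_2\ge y\,(0.58-1.36\,y+0.9\,y^2)$. On $[-\frac12,1)$,
$$H_2\ge0.27+1.44\,c+3.05\,c^2+2c^3\ge0.27+1.44\,c+2.05\,c^2.$$
Both quadratic polynomials have negative discriminant, so $H_2>0$.

We turn to the second statement. For $c\ge0$ we have $\psi_1\le1.8-\frac\pi2-\frac23<0$, while the right-hand side of \eqref{box} is nonnegative. For $c\le0$, the inequality for $\psi_2$ is equivalent to $q\le1+2.2\,y-0.9\,y^2$. This follows from $q\le1+0.58\,y$, since $0\le y\le1$.
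\end{proof}

\end{document}
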